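\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf Nearly one-dimensional singular sets in unforced\\[2mm] Navier--Stokes flows with variable viscosity}\\[8mm]
{\bf ABSTRACT}
\end{center}

\noindent We show that the dimension one in the Caffarelli--Kohn--Nirenberg bound is optimal for the unforced three-dimensional Navier--Stokes equations with variable viscosity. For every $s<1$, we construct a time-independent scalar viscosity, bounded between two positive constants, and smooth compactly supported initial data for which every suitable weak solution has a singular set of Hausdorff dimension at least $s$. The conclusion is stable under perturbations of the data. The viscosity suppresses all but finitely many modes in each cell of a Cantor construction, and the surviving couplings drive a branching energy cascade. The ratio of the largest to the smallest viscosity depends on $s$, and the problem for constant viscosity is not settled here.

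\begin{flushright}
{\it ``...big whirls have little whirls that feed on their velocity,\\
and little whirls have lesser whirls and so on to viscosity...''} \cite{Richardson}
\end{flushright}

\section{Introduction}

The size of the set on which a viscous flow can become singular has been in question since Leray's construction of weak solutions \cite{Leray}. A singularity requires a cascade that dissipates energy of order $r$ at each small scale $r$. A finite supply of energy can therefore feed at most a one-dimensional set. The theorem of Caffarelli, Kohn and Nirenberg \cite{CKN} makes this count rigorous, and it is a long-standing problem whether a flow can come close to saturating it.

The closest result is due to Scheffer \cite{Scheffer}; see also \cite{Ozanski}. He produced singular sets of dimension arbitrarily near one for the {\em Navier--Stokes inequality}. His fields obey the local energy inequality, but they solve the momentum equation only with a singular force tailored to the solution. Evolution equations with blow-up have been obtained by changing the nonlinearity, as in Tao's averaged equation \cite{Tao}, Miller's Fourier-restricted hypodissipative model \cite{Miller} and Palasek's shell model \cite{Palasek}. For the true nonlinearity, blow-up under a smooth force was announced by OpenAI in September 2026; see \cite{LR} for a proof. To our knowledge, none of these works gives an unforced, locally dissipative flow with a singular set of dimension close to one.

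We construct such flows for Newtonian fluids whose viscosity depends on position, a setting studied for instance in \cite{Mikhailov}. The convection term, the pressure and the local energy inequality are the usual ones, and there is no force. Two earlier ideas are essential. One is Tao's use of energy-conserving quadratic circuits to time a cascade \cite{Tao}. The other is the discovery by Camar-Eddine and Seppecher \cite{CS} that high-contrast isotropic elastic media can imitate very general quadratic energies, which we adapt to incompressible flow. The main additional difficulty is that infinitely many branches must work independently, even after some of them have become singular, while the viscosity stays bounded. We deal with it by enclosing each branch in a layered spherical wall through which little besides torque can pass.

Section \ref{sec:review} collects the background. In section \ref{sec:visc}, we state the theorem, define the viscosity and prove the energy bound for one cell. Section \ref{sec:cascade} follows the cascade and completes the proof, and section \ref{sec:disc} lists what remains open. Two time-independent constructions are carried out in the appendices.

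\section{Brief review of suitable weak solutions and elastic networks}\label{sec:review}

\subsection{Suitable weak solutions}

Let $\nu(x)$ be measurable and bounded between two positive constants, and write $Du=\frac12(\nabla u+\nabla u^T)$. We consider
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\dv(2\nu Du),\qquad \dv u=0\qquad\text{on }\R^3\times(0,\infty).
\end{equation}
A {\em suitable weak solution} with divergence-free datum $u_0\in L^2$ is a distributional solution with $u\in L^\infty_tL^2_x$, $\nabla u\in L^2_{t,x}$ and $p\in L^{3/2}_{\rm loc}$, which is weakly continuous in $L^2$, attains $u_0$ strongly, and satisfies the global energy inequality from time $0$ together with
\begin{equation}\label{LEI}
\partial_t\tfrac12|u|^2+\dv\big((\tfrac12|u|^2+p)u-2\nu(Du)u\big)+2\nu|Du|^2\le0.
\end{equation}
With $Q_r(x,t)=B(x,r)\times(t-r^2,t+r^2)$, define its {\em singular set} by
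\[
\Sigma=\Big\{(x,t):\ t>0,\ \limsup_{r\to0}\frac1r\iint_{Q_r(x,t)}|\nabla u|^2>0\Big\}.
\]
The following facts put our theorem in context.
\begin{itemize}
\item Suitable weak solutions exist for every $u_0$, by Leray's mollification of the transport velocity. Indeed, the pressure is a double Riesz transform of the stress and is bounded in $L^2+L^{5/3}$. The approximations are compact in $L^3_{\rm loc}$, and (\ref{LEI}) follows by lower semicontinuity.
\item The set $\Sigma$ has zero one-dimensional parabolic Hausdorff measure. The covering argument of \cite{CKN} uses only $\nabla u\in L^2_{t,x}$, so it applies to every $\nu$. For constant $\nu$, the solution is locally bounded off $\Sigma$ \cite{CKN}.
\item If $\nabla u\in L^\infty_tL^2_x$, then $\Sigma$ is empty. This covers the linear Stokes flow with $H^1$ data and any $\nu$, because $\int\nu|Du|^2$ decreases along that flow. Roughness of $\nu$ by itself thus produces no points of $\Sigma$.
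\end{itemize}

\subsection{Elastic networks}

A {\em rigid motion} is a field $R(x)=U+\omega\times x$. A {\em network} consists of finitely many nodes $p\in\R^3$, carrying vectors $U_p$, and bars $e=[p,p']$ with constants $k_e>0$. Its energy is $\sum_ek_ee(U)^2$, where
\[
e(U)=(U_p-U_{p'})\cdot\frac{p-p'}{|p-p'|}.
\]
Some nodes are designated as terminals. The {\em response} is the energy minimized over the vectors at the remaining nodes. We use the following result of \cite{CS}, in the form of \cite[Theorem 1]{GMO}.
\begin{itemize}
\item For any finite set of terminals, every nonnegative quadratic form in the terminal vectors that vanishes on rigid motions is the response of a network. The other nodes can be placed in any neighborhood of the convex hull of the terminals.
\end{itemize}

\section{The self-similar viscosity}\label{sec:visc}

\begin{theorem}\label{main}
For every $s\in(0,1)$ there exist a measurable viscosity $\nu:\R^3\to(0,\infty)$ taking finitely many values, a Cantor set $\mathcal C\subset\R^3$ of Hausdorff dimension at least $s$, a divergence-free $u_*\in C_c^\infty(\R^3)$ and $\rho>0$ with the following property. Let $u$ be any suitable weak solution of (\ref{NS}) with
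\[
\|u_0-u_*\|_{L^2}+\|u_0-u_*\|_{L^3}<\rho.
\]
Then for every $x\in\mathcal C$ there is a time $t_x\in(0,1)$ such that
\begin{equation}\label{sing}
\liminf_{r\to0}\frac1r\iint_{Q_r(x,t_x)}|\nabla u|^2>0,\qquad
\liminf_{r\to0}\,r\|u\|_{L^\infty(Q_r(x,t_x))}>0.
\end{equation}
In particular, $\Sigma$ has Euclidean and parabolic Hausdorff dimension at least $s$.
\end{theorem}

Some comments and conventions precede the proof.
\begin{itemize}
\item Replacing $u$ by $\kappa^{-1}u(x,t/\kappa)$ changes $\nu$ to $\nu/\kappa$. Up to a change of time unit we may therefore take $\nu\ge1$: the singular flow is obtained by {\em adding} viscosity to the standard equation.
\item We insert a small constant $\sigma$ in front of $u\cdot\nabla u$ and of the cubic term in (\ref{LEI}). Multiplying $u$ and $p$ by $\sigma$ removes it.
\item The parameters are chosen in the order
\begin{equation}\label{order}
N,\quad \La,\quad \eps,\quad \sigma,\quad P,\quad \delta,\quad \tau,\quad \eta,\quad K,\quad \rho.
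\end{equation}
Here $N,\La,K$ are large, $P$ is a polynomial, and the others are small. Each may depend on its predecessors.
\item The letter $C$ denotes absolute constants, $B_r=B(0,r)$, $S_{a,b}=\{a<|x|<b\}$, $J(x)=e_3\times x$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product.
\end{itemize}

\subsection{Cells and active modes}

Put $M=\lceil\La^s\rceil$ and $m=(M/\La)^{1/4}$. Since $s<1$, we have $m\to0$ as $\La\to\infty$. Choose $M$ disjoint closed balls $\bar B(x_i,6/\La)\subset B_{1/2}$. The maps $x\mapsto x_i+x/\La$ generate a Cantor set $\mathcal C$ of dimension $\log M/\log\La\ge s$. The images of $B_4$ under their $n$-fold compositions are the {\em cells} of generation $n$. Let
\[
\cO=B_1\setminus\bigcup_i\bar B(x_i,4/\La).
\]
Fix a smooth radial $\chi$ with $\chi=1$ on $B_5$ and support in $B_6$. The divergence-free field
\[
\Theta(x)=\sum_i\La\,(\chi J)(\La(x-x_i)),\qquad \|\Theta\|_{L^2}\le Cm^2,
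\]
rotates each cell of generation one rigidly.

The circuit in each cell is built around a linear filter. Let $\xi^*(t)\in\R^3$ vanish for $t\le0$ and solve
\[
\dot\xi^*=-A\xi^*+e^{-t}e_1\quad(t>0),\qquad
A=\begin{pmatrix}2&-1&0\\-1&2&-1\\0&-1&2\end{pmatrix}.
\]
Since $\xi_2^*\sim t^2/2$ and $\xi_3^*\sim t^3/6$, there are absolute constants $t_*\in(0,\frac12)$ and $\lambda>0$ such that $\xi_3^*$ increases strictly on $[0,2t_*]$ and
\begin{equation}\label{tstar}
\xi_2^*(t_*)>\lambda,\qquad \xi_2^*(t_*)-2\xi_3^*(t_*)>\lambda.
\end{equation}
Define the switch
\[
g(\xi)=\chi_1(\xi_2)\,\chi_2\big(\La^2(\xi_3-\xi_3^*(t_*))\big),
\]
where $\chi_1,\chi_2:\R\to[0,1]$ are continuous and nondecreasing, $\chi_1$ rises from $0$ to $1$ on $[\lambda/2,\lambda]$, and $\chi_2$ does so on $[0,\lambda/(2N)]$. The function $g/\xi_2$, extended by zero, is continuous. Let
\[
P=\sum_{|\alpha|\ge1}p_\alpha\xi^\alpha
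\]
be a polynomial in $(\xi_2,\xi_3)$ that approximates it closely on $|\xi|\le N$.

For each monomial in $(\xi_2,\xi_3)$ with $2\le|\alpha|\le\deg P$, introduce a variable $z_\alpha$ and fix a factorization $\xi^\alpha=\xi^{\alpha^-}\xi_{j(\alpha)}$. For $|\alpha|=1$, the symbol $z_\alpha$ stands for $\xi^\alpha$ itself. The mode amplitudes are $X=(\xi,y,z)$, with $y\in\R$. Set $c=\sum p_\alpha z_\alpha$, which is linear in $X$, and
\begin{align*}
G(X)&=\mu|\xi|^2+my^2+\tau\delta|z|^2,\\
q(X)&=\mu\,\xi\cdot A\xi+m\La^2y^2+\tau|z|^2,\\
\beta(X,X')&=m\La^2c\,(\xi_2y'-y\xi_2')+\tau\sum_{|\alpha|\ge2}z_{\alpha^-}\big(\xi_{j(\alpha)}z_\alpha'-z_\alpha\xi_{j(\alpha)}'\big).
\end{align*}
The absolute constant $\mu>0$ is fixed in appendix A. These forms will be the inertia, the dissipation and the couplings of the modes. A quadratic form and its polarization are denoted by the same letter.

\begin{proposition}\label{modes}
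There is a linear map $\Phi_0$ from amplitudes to divergence-free fields in $C_c^\infty(S_{3/4,1})$ such that, with $\Phi X=\Phi_0X+y\Theta$ and for every rigid motion $R=U+\omega\times x$,
\begin{gather}
\|\Phi_0X\|_{L^2}^2=G(X),\qquad \langle R,\Phi_0X\rangle=-\mu\omega_3\xi_1,\label{gram}\\
\sigma\int(R+\Phi X)\otimes(R+\Phi X):\nabla\Phi X'=\beta(X,X').\label{coupling}
\end{gather}
\end{proposition}

The map $X\mapsto D\Phi X$ is injective, and its values have compact support in $\cO$. We can therefore fix a linear map $u\mapsto X(u)$ with $X(\Phi X+R)=X$, whose components have the form $\int F:Du$ with $F\in C_c^\infty(\cO)$.

\begin{proposition}\label{realize}
There is $\kappa\in(0,1)$ such that the following holds for every $\eta>0$. There exist $\nu_0:\cO\to[\kappa,\infty)$ taking finitely many values, and a linear map $\Psi$ into smooth divergence-free fields, with $(\Psi-\Phi)X'$ compactly supported in $\cO$ and of $H^1$ norm at most $\eta|X'|$. With $a(u)=\int_\cO2\nu_0|Du|^2$, every divergence-free $u\in H^1(\cO)$ satisfies
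\begin{equation}\label{form}
q(X(u))\le(1+\eta)a(u),\qquad |a(u,\Psi X')-q(X(u),X')|\le\eta|X'|a(u)^{1/2},
\end{equation}
and has a decomposition
\begin{equation}\label{close}
u=R+\Phi X(u)+v,\qquad R\text{ rigid},\qquad \|v\|_{L^2(\cO)}+\|v\|_{L^2(\partial\cO)}\le\eta\,a(u)^{1/2}.
\end{equation}
\end{proposition}

These two propositions are proved in appendices A and B. Taking $K\ge\max(N,\sup\nu_0)$, we define $\nu$ almost everywhere by
\begin{equation}\label{nu}
\nu=\begin{cases}\nu_0&\text{on }\cO,\\ N&\text{on }S_{1,2},\\ K&\text{on }S_{2,3},\\ K\eps^{-2}&\text{for }|x|>3,\end{cases}
\qquad \nu(x_i+x/\La)=\nu(x)\quad\text{for }|x|<4.
\end{equation}
The initial datum is $u_*=\Phi X_*$, where $X_*$ has $\xi=\xi^*(t_*)$, $y=0$ and $z_\alpha=\xi^\alpha$.

We view a cell of generation $n$ with center $x_c$ through the rescaled solution
\[
\La^{-n}u(x_c+\La^{-n}x,\La^{-2n}t).
\]
By (\ref{nu}), it solves the same equation on $B_4$, with the same viscosity. Its initial $L^2(B_4)$ norm is at most $C$ for $n=0$, and at most $C\rho$ for $n\ge1$ by the scale invariance of $L^3$.

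\subsection{Energy bound in one cell}

Let $f:[0,\infty)\to[0,1]$ be measurable and put $\Omega(t)=\int_0^te^{t'-t}f(t')\,dt'$. We call a cell {\em driven by $f$} if its rescaled solution satisfies, for all $t\ge0$,
\begin{gather}
\|u(t)\|^2_{L^2(B_4)}+\int_t^{t+1}\cA\le\La N^2,\qquad\text{where }\cA=\int_{B_4}2\nu|Du|^2,\label{H1}\\
\int_t^{t+1}\|u-\Omega J\|^2_{H^1(S_{2,4})}\le N^{-2}.\label{H2}
\end{gather}
The factor $\La$ in (\ref{H1}) is lost when an energy bound is passed from a cell to its children. The purpose of the wall is to recover it.

For divergence-free $u$, let $h_r$ be harmonic in $B_r$ with $\partial_nh_r=u\cdot n$ on $\partial B_r$. Then $\mathbb P_ru=1_{B_r}(u-\nabla h_r)$ is the orthogonal projection onto divergence-free fields supported in $\bar B_r$. Let $\Pi u=\omega(|x|)\times x$ be the $L^2$ projection onto rotations, taken on each sphere, and put $u'=u-\Pi u$. Finally, let $\phi_0$ be the radial function equal to $1$ for $r\le1$, to $(8r^{-3}-1)/7$ for $1\le r\le2$, and to $0$ for $r\ge2$.

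\begin{proposition}\label{energy}
In a driven cell, for all $t\ge0$,
\begin{equation}\label{E}
\|\mathbb P_1u(t)\|_{L^2}^2+\langle u(t),\phi_0J\rangle^2+\int_t^{t+1}\Big(\int_{B_1}2\nu|Du|^2+N|\omega(1)|^2\Big)\le CN.
\end{equation}
\end{proposition}

\begin{proof}
{\em Step 1: a cutoff without pressure.} Choose a smooth nonincreasing radial $\phi$ with
\[
\phi=1\ \ (r\le3-\eps),\qquad \phi=0\ \ (r\ge3-\eps^{3/2}),\qquad |\phi'|\le\frac{C}{(3-r)|\log\eps|}.
\]
In the spirit of Wolf's local pressure projections \cite{Wolf}, define
\[
\zeta[u]=\int1_{B_r}\nabla h_r\,|\phi'(r)|\,dr,\qquad Tu=\phi u-\zeta[u]-(\phi-\phi_0)\Pi u.
\]
The field $\Pi u$ is divergence-free and tangent to spheres, so
\begin{equation}\label{Edef}
\cE:=\langle Tu,u\rangle=\int\|\mathbb P_ru'\|^2_{L^2}|\phi'(r)|\,dr+\int\phi_0|\Pi u|^2.
\end{equation}
Thus $\cE$ controls the first two terms of (\ref{E}).

We have $\dv\zeta[u]=u\cdot\nabla\phi$ and $\curl\zeta[u]=\nabla\phi\times\nabla h_r|_{r=|x|}$. On a sphere, the map from $\partial_nh$ to the tangential gradient of $h$ is a classical singular integral. The div--curl estimate therefore gives
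\begin{equation}\label{divcurl}
\|\nabla\zeta[u]\|_{L^\ell}\le C\|\phi'u\|_{L^\ell},\qquad \ell=2,3.
\end{equation}

Apply (\ref{LEI}) to $\phi$, and subtract the momentum equation tested with $\zeta[u]$ and with $(\phi-\phi_0)\Pi u$. These two maps are symmetric on divergence-free fields, so mollification in time justifies the tests once the integrals are known to converge. The pressure integrals converge by (\ref{divcurl}) and cancel. Every cubic integral is bounded by
\begin{equation}\label{cubic}
C_\eps\,\sigma\,\|u\|_{L^2(B_4)}\big(\|u\|^2_{L^2(B_4)}+\cA\big).
\end{equation}
On $S_{1,4}$, where $\nu\ge1$, this follows from Korn's inequality, interpolation for $\|u\|_{L^3}$, and (\ref{divcurl}). For the term containing $\Pi u$, use the equivalence of norms on the rotations of a sphere and the embedding $H^1\subset L^\infty_rL^2(\mathbb S^2)$. On $B_1$, use the interior estimate $\|\nabla\zeta[u]\|_{L^\infty(B_1)}\le C\|u\|_{L^2(B_4)}$. By (\ref{H1}) and the choice of $\sigma$, the integral of (\ref{cubic}) over any unit time interval is at most $1$.

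{\em Step 2: the viscous term.} Let $w$ be $u'$ minus its mean over $S_{3,4}$. Since $T$ annihilates constants, $Tu=\phi w+\phi_0\Pi u-\zeta[w]$. Korn's inequality and the trace theorem give
\begin{equation}\label{wall}
\|w\|^2_{H^1(S_{2,4})}\le C\cA/K,\qquad \|w\|^2_{L^2(\partial B_3)}\le C\eps^2\cA/K.
\end{equation}
By Hardy's inequality along radii,
\[
\|\phi'w\|^2_{L^2}\le\frac C{|\log\eps|^2}\Big(\|w\|_{H^1(S_{2,4})}^2+\eps^{-3/2}\|w\|^2_{L^2(\partial B_3)}\Big)\le\frac{C\cA}{K|\log\eps|^2}.
\]
Outside the children we have $\nu\le K$ in $B_3$. There, the terms containing $\nabla\phi\otimes w$ or $\nabla\zeta[w]$ contribute at most $C\cA/|\log\eps|$ to $\int2\nu Du:D(Tu)$.

Inside the children, $\nu$ reaches $K\eps^{-2}$, and a better estimate is needed. For $x\in B_1$ and $3-\eps\le r\le3$, the value $\nabla^2h_r(x)$ associated with $w$ is the integral of $w\cdot n$ over $\partial B_r$ against a uniformly smooth kernel. Extend the kernel as a constant along radii and apply the divergence theorem in $S_{r,3}$. With (\ref{wall}), this gives
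\[
\|\nabla\zeta[w]\|_{L^\infty(B_1)}\le C\big(\|w\|_{L^1(\partial B_3)}+\|w\|_{L^1(S_{3-\eps,3})}\big)\le C\eps(\cA/K)^{1/2}.
\]
The children have total volume $CM\La^{-3}$, so they contribute at most $C\cA(M\La^{-3})^{1/2}$. Over a unit time interval, all these errors add up to at most
\[
C\La N^2/|\log\eps|+CN^2m^2\le1.
\]

For the remaining terms, use the identity $\int_{\partial B_r}x\times2(Du)n=\frac{8\pi}3r^4\omega'(r)$. It shows that $Du'$ is orthogonal, on each sphere, to the strain of any field $\tilde\omega(|x|)\times x$. Moreover $r^4\phi_0'=-24/7$ on $(1,2)$. With $k=64\pi N/7$, we obtain
\[
\frac{8\pi N}3\int_1^2r^4\omega'\cdot(\phi_0\omega)'\,dr=\frac{8\pi N}3\int_1^2r^4\phi_0|\omega'|^2dr+\frac k2\big(|\omega(1)|^2-|\omega(2)|^2\big).
\]
Dropping the nonnegative contribution of $S_{2,3}$, we arrive at
\begin{equation}\label{diffineq}
\tfrac12\dot\cE+\cD\le\tfrac k2|\omega(2)|^2+b(t),\qquad \int_t^{t+1}|b|\le C,
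\end{equation}
where
\[
\cD=\int_{B_1}2\nu|Du|^2+2N\int_{S_{1,2}}|Du'|^2+\frac{8\pi N}3\int_1^2r^4\phi_0|\omega'|^2dr+\frac k2|\omega(1)|^2.
\]

{\em Step 3: a Poincar\'e inequality with an absolute constant.} Let $C_*$ be the best constant, over divergence-free fields, in
\begin{equation}\label{poinc}
\|u\|^2_{L^2(B_1)}\le C_*\,\mathcal F,\qquad \mathcal F=\int_{B_1}2\nu|Du|^2+\|u\|^2_{L^2(\partial B_1)}.
\end{equation}
It is finite because $\nu\ge\kappa$. In (\ref{close}), the trace on $\partial B_1$ gives $|R|^2\le C\mathcal F$. The definitions of $G,q,\Theta$ give
\[
\|\Phi X\|^2_{L^2(\cO)}+\|\Phi X\|^2_{L^2(\partial\cO)}\le Cq(X).
\]
By (\ref{form}), then, $\|u\|^2_{L^2(\cO)}+\|u\|^2_{L^2(\partial\cO)}\le C\mathcal F$. In each child, apply (\ref{poinc}) and Korn's inequality on $S_{1,4}$ to the rescaled field. Scaling back and summing bounds the squared $L^2$ norm over the children by $C(1+C_*)\La^{-1}\mathcal F$. Hence $C_*\le C+C(1+C_*)/\La$, and so $C_*\le C$.

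Korn's inequality also bounds $\|u'\|^2_{H^1(S_{1,4})}$, and hence $\|u\|^2_{L^2(\partial B_1)}$, by $C(\cD+\|u\|^2_{H^1(S_{2,4})})$. Since $\phi_0$ decreases, $\phi_0(r)|\omega(r)|^2\le C\cD$ for $1\le r\le2$. Together with (\ref{Edef}) and (\ref{poinc}), this proves
\[
\cE\le C\big(\cD+\|u\|^2_{H^1(S_{2,4})}\big).
\]
By (\ref{H2}) and (\ref{diffineq}), $\dot\cE+C^{-1}\cE+\cD$ is bounded above by a function whose integrals over unit intervals are at most $CN$. Since $\cE(0)\le C$, Gronwall's lemma gives (\ref{E}) for almost every $t$. Weak continuity extends it to all $t$.
\end{proof}

\section{The branching cascade}\label{sec:cascade}

In this section, $o(1)$ denotes a quantity that can be made arbitrarily small by the choice of $P,\delta,\tau,\eta,K,\rho$ in the order (\ref{order}), with $N,\La,\eps,\sigma$ fixed. The smallness is uniform in time, in the cell and in the solution. We write $o_*(1)$ for a function of time whose $L^1$ norm on every unit interval is $o(1)$.

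\subsection{Mode equations}

In a driven cell, define absolutely continuous amplitudes $(\xi,\tilde y,z)$ by
\begin{equation}\label{amp}
G\big((\xi,\tilde y,z),X'\big)=\langle u,\Psi X'\rangle\quad\text{for all }X',
\end{equation}
and put $y=\tilde y-\langle u,\Theta\rangle/m$. All the test fields here are divergence-free and supported in $B_1$. Thus (\ref{E}) gives
\begin{equation}\label{ampbound}
|\xi|\le CN^{1/2}\le N,\qquad |y-\tilde y|\le CmN^{1/2}.
\end{equation}

\begin{proposition}\label{drive}
In a driven cell, $|y|\le2$ and
\begin{equation}\label{xi}
\dot\xi=-A\big(\xi+\omega_3(1)e_1\big)-\frac{m\La^2}{\mu}\,\frac{g(\xi)}{\xi_2}\,y\,e_2+o_*(1).
\end{equation}
Each child of the cell is driven by $t\mapsto g(\xi(t/\La^2))$.
\end{proposition}

\begin{proof}
In (\ref{close}), the angular velocity of $R$ differs from $\omega(1)$ by at most $C\eta a(u)^{1/2}$. Combining (\ref{gram}), (\ref{close}) and (\ref{amp}) yields
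\begin{equation}\label{Xu}
X(u)=\big(\xi+\omega_3(1)e_1,\,y,\,z\big)+O\big(\eta\,(a(u)^{1/2}+\|u\|_{L^2(B_1)})\big).
\end{equation}
In this paragraph, implied constants may depend on the parameters preceding $\eta$. Test the momentum equation with $\Psi X'$. This field is rigid in the children, so both the viscous and the convective integrals reduce to $\cO$. The first is given by (\ref{form}). In the second, replacing $\Psi$ by $\Phi$ costs $O(\eta\|u\|^2_{L^4(\cO)})$, which Korn's inequality controls because $\kappa$ is independent of $\eta$. We then use (\ref{close}), (\ref{coupling}) and (\ref{Xu}), noting that $\beta$ does not involve $\xi_1$. The result is
\begin{align}
\dot\xi&=-A\big(\xi+\omega_3(1)e_1\big)-\frac{m\La^2}\mu\,c\,y\,e_2-\frac\tau\mu\sum_{|\alpha|\ge2}z_{\alpha^-}z_\alpha e_{j(\alpha)}+o_*(1),\label{ode1}\\
\dot{\tilde y}&=\La^2(-y+c\,\xi_2)+o_*(1),\label{ode2}\\
\dot z_\alpha&=\delta^{-1}\big(-z_\alpha+z_{\alpha^-}\xi_{j(\alpha)}\big)+o_*(1).\label{ode3}
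\end{align}
The errors are $O(\eta)$ in $L^1$ on unit intervals. Initially $\tilde y=o(1)$ and $z_\alpha=\xi^\alpha+o(1)$.

By (\ref{ampbound}), (\ref{ode3}) and induction on $|\alpha|$, the variables $z_\alpha$ are bounded independently of $\delta$ and $\tau$. The same then holds for $c$ and, by (\ref{ode2}), for $y$. Equations (\ref{ode1}) and (\ref{E}) now give
\[
|\xi(t)-\xi(t')|\le C_{N,\La,P}|t-t'|^{1/2}+o(1)\qquad(|t-t'|\le1).
\]
For small $\delta$, a second induction in (\ref{ode3}) gives $z_\alpha=\xi^\alpha+o(1)$. Hence $c=g(\xi)/\xi_2+o(1)$. Solving (\ref{ode2}) and using (\ref{ampbound}), we find
\begin{equation}\label{y}
\Big|y(t)-\int_0^t\La^2e^{\La^2(t'-t)}g(\xi(t'))\,dt'\Big|\le CmN^{1/2}+o(1).
\end{equation}
In particular $|y|\le2$, and (\ref{xi}) follows from (\ref{ode1}) for small $\tau$.

We next check (\ref{H1}) for a child. Its rescaled dissipation over a unit time interval is at most $C\La N$, by (\ref{E}). Write $u=\mathbb P_1u+\nabla h_1$ in $B_1$. The first term contributes at most $C\La N$ to the rescaled squared $L^2$ norm. The second is harmonic, so it contributes at most $C\La^{-2}\cdot\La N^2$. The total is below $\La N^2$.

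For (\ref{H2}), note that $\Phi X$ vanishes on $S_{1/2,3/4}$. Thus (\ref{close}) and (\ref{H1}) give $|R|\le CN\La^{1/2}+C\eta a(u)^{1/2}$. Rescaling to a child divides $R$ by $\La$ and turns $\Theta$ into $J$. By (\ref{close}) and (\ref{Xu}), the rescaled trace on $\partial B_4$ therefore differs from $yJ$ by at most $CN\La^{-1/2}+o(1)$, in $L^2$ over unit time intervals. The strain in $S_{2,4}$ is $o(1)$ in the same sense, because $\nu\ge K$ there. Korn's inequality and (\ref{y}) bound the square root of the left side of (\ref{H2}) by
\[
CN\La^{-1/2}+CmN^{1/2}+o(1)\le N^{-1}.\qedhere
\]
\end{proof}

The cell of generation zero is driven by $f=0$. Indeed, (\ref{H1}) follows from the global energy inequality. So does (\ref{H2}), by the exterior Korn--Sobolev inequality $\|u\|_{H^1(S_{2,4})}\le C\|Du\|_{L^2(|x|>2)}$ and the choice of $K$. By induction, {\em every cell is driven}, for all time and whether or not singularities have occurred elsewhere.

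\subsection{Ignition and blow-up on the Cantor set}

A cell driven by $f$ is {\em ignited at time $t_0$}, in its own units, if
\[
f=0\ \text{ on }[0,t_0),\qquad f=1\ \text{ on }[t_0+N^{-1},t_0+1].
\]

\begin{proposition}\label{ignite}
The cells of generation one are ignited at time $0$. If a cell of generation $n\ge1$ is ignited at time $t_0$, there is $t_1\in[t_0+t_*/2,\,t_0+1]$ such that all its children are ignited at their time $\La^2t_1$. Moreover, $\xi_2\ge\lambda$ on $[t_1-C^{-1},t_1]$.
\end{proposition}

\begin{proof}
Consider an ignited cell with $n\ge1$. Testing the momentum equation with $\phi_0J$ gives
\[
\frac d{dt}\langle u,\phi_0J\rangle=k\big(\omega_3(2)-\omega_3(1)\big)+O(\sigma\La N^2).
\]
By (\ref{H2}) and (\ref{E}), the difference $\omega_3(1)-\Omega$ is thus the sum of two terms. One is the derivative of a function bounded by $CN^{-1/2}$, and the other has $L^1$ norm at most $C/N$ on unit intervals. Ignition means that $\Omega(t)=(1-e^{t_0-t})_++O(N^{-1})$ for $t\le t_0+1$.

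Let $t_1$ be the first time at which $\xi_3=\xi_3^*(t_*)$, with $t_1=\infty$ if there is none. Before $t_1$ we have $g(\xi)=0$, so (\ref{xi}) is a stable linear system with $\xi(0)=o(1)$. For the exact input $(1-e^{t_0-t})_+$ and zero initial value, its solution would be
\[
\xi^*(t-t_0)-(1-e^{t_0-t})_+e_1.
\]
Duhamel's formula and one integration by parts therefore give
\begin{equation}\label{track}
|\xi_j(t)-\xi_j^*(t-t_0)|\le CN^{-1/2}\qquad\text{for }j=2,3,\quad 0\le t\le\min(t_1,t_0+1).
\end{equation}
The constant is independent of $t_0$ because $A$ is positive definite. Since $\xi_3^*$ increases strictly on $[0,2t_*]$, the difference $t_1-t_0$ is as close to $t_*$ as we wish when $N$ is large. This proves the assertions about the location of $t_1$ and the size of $\xi_2$. It also shows that $\xi(t_1)$ satisfies both inequalities (\ref{tstar}) with an absolute margin.

On $[t_1,t_1+\La^{-2}]$, equations (\ref{xi}) and (\ref{E}) show that $\xi$ changes by at most
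\[
C(N^{1/2}\La^{-1}+m)+o(1).
\]
Hence $\xi_2>\lambda$ and $\xi_2-2\xi_3>\lambda$ throughout this interval. The third component of (\ref{xi}) is $\dot\xi_3=\xi_2-2\xi_3+o_*(1)$, so
\[
\xi_3(t)\ge\xi_3^*(t_*)+\lambda(t-t_1)-o(1).
\]
It follows that $g(\xi(t))=1$ for $N^{-1}\le\La^2(t-t_1)\le1$. By Proposition \ref{drive}, the children are ignited.

In generation zero, $\xi(0)=\xi^*(t_*)+o(1)$, and the last paragraph applies with $t_1=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $x\in\mathcal C$. For $n\ge1$, let $T_n$ be the ignition time supplied by Proposition \ref{ignite} for the cell of generation $n$ containing $x$, in the original units. Then
\[
T_1=0,\qquad \tfrac12t_*\La^{-2n}\le T_{n+1}-T_n\le\La^{-2n}.
\]
Thus $T_n$ increases to a limit $t_x\in(0,1)$, and $t_x-T_n\le2\La^{-2n}$.

In the rescaled variables of this cell, $\mu\xi_2$ is the pairing of $u$ with a divergence-free field supported in $B_1$, of $L^2$ norm at most $C$. Such a field has mean zero. Whenever $\xi_2\ge\lambda$, we therefore have
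\[
\|u\|_{L^2(B_1)}\ge C^{-1},\qquad \|\nabla u\|_{L^2(B_1)}\ge C^{-1}.
\]
By Proposition \ref{ignite}, this holds on a time interval of length $C^{-1}$ ending at $t_1$. Scaling back gives both bounds in (\ref{sing}) along $r=2\La^{-n}$. Monotonicity of the cylinders extends them to all small $r$, with constants depending on $\La$.

The spatial projection of $\Sigma$ thus contains $\mathcal C$. This projection is Lipschitz for the Euclidean and the parabolic metric, which gives the dimension bound.
\end{proof}

\section{Discussion and outlook}\label{sec:disc}

Within the class of bounded, uniformly positive viscosities, the supremum of the dimensions of singular sets of unforced suitable weak solutions is exactly one. For the classical equation, this leaves the following picture.
\begin{itemize}
\item The momentum equation, the pointwise form of the nonlinearity and the local energy inequality do not by themselves imply a bound $\dim\Sigma\le s_0<1$. A proof of such a bound must use more about the viscous term than its uniform ellipticity with unspecified constants.
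\item Our construction gives no useful estimate on $\sup\nu/\inf\nu$. It remains possible that each fixed contrast forces a dimension strictly below one.
\item The times $t_x$ may vary with $x$. We do not claim that the whole Cantor set becomes singular simultaneously, as it does in Scheffer's example.
\end{itemize}

\section*{Appendix A: Realization of the mode couplings}

We prove Proposition \ref{modes}. Choose a divergence-free $\varphi_0\in C_c^\infty(S_{3/4,7/8})$ with $\int x\times\varphi_0=-e_3$, and set $\mu=\|\varphi_0\|_{L^2}^{-2}$. The variable $\xi_1$ is represented by $\mu\xi_1\varphi_0$.

For any single divergence-free $\varphi\in C_c^\infty$ and any scalar $t$,
\[
\int(R+t\varphi)\otimes(R+t\varphi):\nabla\varphi=0,
\]
because $\nabla R$ is skew and $R\cdot\nabla R$ is a gradient. Such fields, including $\varphi_0$ and $\Theta$, contribute nothing to (\ref{coupling}) when their supports are disjoint from all the others.

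For linear forms $\ell_1,\ell_2,\ell_3$ in the remaining variables, write
\[
[\ell_1;\ell_2,\ell_3]=\ell_1(X)\big(\ell_2(X)\ell_3(X')-\ell_3(X)\ell_2(X')\big).
\]
These are the rotor gates of \cite{Tao}, and $\beta$ is a sum of them. Choose divergence-free $\varphi,\psi\in C_c^\infty$ with $\int\varphi\otimes\varphi:\nabla\psi=1$, which is possible whenever $\varphi$ is not a steady Euler flow. Place the two fields $\pm\ell_1(X)\varphi+\ell_2(X)\psi$ on disjoint supports. Their total contribution to $\int\Phi X\otimes\Phi X:\nabla\Phi X'$ is $2[\ell_1;\ell_1,\ell_2]$.

Contributions from disjoint supports add, and either sign is available. By polarization we can realize $H_{12;3}=[\ell_1;\ell_2,\ell_3]+[\ell_2;\ell_1,\ell_3]$, and hence also
\[
H_{12;3}-H_{13;2}=3[\ell_1;\ell_2,\ell_3].
\]
In this way we realize $\beta/(8\sigma)$.

The rescaling $v\mapsto r^{-2/3}v(\cdot/r)$ preserves these integrals and multiplies squared $L^2$ norms by $r^{5/3}$. We can thus fit the construction into a small ball in the positive octant of $S_{7/8,1}$, with Gram form strictly below $G/8$ in the remaining variables. Write the deficit as a sum of squares of linear forms, and supply each square by a single field with its own support in that ball.

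Finally, take the eight images under the coordinate reflections. The average of any rigid motion under this group is zero. Therefore the pairing with $R$ and all terms linear in $R$ cancel, which proves (\ref{gram}) and (\ref{coupling}).\qed

\section*{Appendix B: Realization of the dissipation}

We prove Proposition \ref{realize}, following the strategy of \cite{CS} while keeping all comparison fields divergence-free. Fix $\kappa\in(0,1)$ so small that $q_1(X)=q(X)-2\kappa\|D\Phi X\|_{L^2}^2$ is positive definite.

Consider quadratic forms $a$ on the divergence-free fields in $H^1(\cO)$, with the value $+\infty$ allowed, that are invariant under adding rigid motions and satisfy $a(u)\ge2\kappa\|Du\|^2_{L^2}$. Call $(a,\Psi)$ {\em $\eta$-good} if $a(\Psi X')<\infty$, the map $\Psi$ is as in Proposition \ref{realize}, and (\ref{form})--(\ref{close}) hold whenever $a(u)<\infty$. The form $a_0(R+\Phi X)=q(X)$, equal to $+\infty$ on all other fields, is $0$-good with $\Psi=\Phi$.

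Suppose that $(a,\Psi)$ is $\eta$-good and that $(a_n,\Psi_n)$ satisfies two conditions.
\begin{itemize}
\item If $u_n\rightharpoonup u$ in $H^1$, then $a(u)\le\liminf a_n(u_n)$.
\item For $X'$ in a basis, $\Psi_nX'\to\Psi X'$ in $H^1$ and $a_n(\Psi_nX')\to a(\Psi X')$. The differences are smooth, divergence-free and compactly supported in $\cO$.
\end{itemize}
Then $(a_n,\Psi_n)$ is $\eta'$-good for any $\eta'>\eta$ and all large $n$. To see this, normalize a sequence of counterexamples by $a_n(u_n)=1$. After subtracting rigid motions, Korn's inequality gives a weak limit $u$ along a subsequence, with $a(u)\le1$. The convergence is strong in $L^2(\cO)$ and $L^2(\partial\cO)$. Applying the first condition to $\Psi_nX'+tu_n$ and letting $t\to0^\pm$ gives $a_n(u_n,\Psi_nX')\to a(u,\Psi X')$. The limit then contradicts (\ref{form}) or (\ref{close}) for $a$.

It suffices to pass from $a_0$ to a scalar viscosity by finitely many approximations of this kind. In each step, $v$ denotes one of the current basis fields $\Psi X'$.

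\medskip
{\em Step 1: finitely many constraints.} Let $F_i\in C_c^\infty(\cO)$ be dense in the space of symmetric matrix fields in $L^2(\cO)$, and put
\[
a_n(u)=2\kappa\|Du\|_{L^2}^2+q_1(X(u))+n\sum_{i\le n}\Big(\int F_i:D(u-\Phi X(u))\Big)^2.
\]
These weakly lower semicontinuous forms increase to $a_0$, and we take $\Psi_n=\Phi$. The new form is $2\kappa\|Du\|_{L^2}^2$ plus finitely many squares $\ell(u)^2$. Each $\ell(u)=\int f\cdot u$ has $f\in C_c^\infty(\cO)$ and vanishes on rigid motions.

\medskip
{\em Step 2: rigid terminals.} Cover the supports of the $f$'s by grid cubes of side $h$, with centers $p$. Require $u$ to be rigid on each $B(p,h^2)$, and replace $\ell$ by
\[
\ell_h(u)=h^3\sum_pf(p)\cdot(u-R_hu)(p),
\]
where $R_hu$ is the least-squares rigid fit to the values $u(p)$. By the Sobolev--Poincar\'e inequality, $u(p)$ differs from the mean over its cube by at most $Ch^{-1}\|\nabla u\|_{L^2(\text{cube})}$. The sum of the squared differences, with weights $h^3$, is thus $O(h\|\nabla u\|_{L^2}^2)$. Hence $\ell_h(u_h)\to\ell(u)$ when $u_h\rightharpoonup u$, which gives the first condition.

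For the second, cut off a vector potential of $v(p)-v$ in $B(p,2h^2)$ and add its curl to $v$. The new field equals $v(p)$ near $\bar B(p,h^2)$. The correction has bounded gradient and total support of volume $O(h^3)$, as required.

\medskip
{\em Step 3: a network avoiding the holes.} The complement $\cO'$ of the closed terminal balls in $\cO$ is connected. Fix a ball $B_*\subset\cO'$. Each functional now has the form $\ell(U)=\sum F_p\cdot U_p$.

A vector $F_p$ can be resolved along three bars joining $p$ to generic points near any prescribed point. Each component can then be moved to the far end of its bar, at the cost of a multiple of $e(U)$. Repeat this along a polygonal path that leaves the ball around $p$ and continues in $\cO'$ to $B_*$. We obtain
\[
\ell(U)=\ell'(U)+\sum_e\lambda_ee(U),
\]
where $\ell'$ involves only nodes in $B_*$ and vanishes on rigid motions. The new bars form trees, so all their elongations can be made zero for any terminal vectors. The minimum of $\ell'^2+n\sum e(U)^2$ over the new nodes therefore tends to $\ell^2$ as $n\to\infty$.

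By the result quoted in section \ref{sec:review}, $\ell'^2$ is the response of a network in $B_*$. Its terminals are generic, and we may assume that there are at least four. Add bars with very small constants between all its nodes. This changes the response arbitrarily little and makes the energy positive definite in the interior variables, so that the response depends continuously on the interior positions. After a generic perturbation, any two bars of the whole construction meet only at a common endpoint. Each of these small changes of a finite-dimensional form satisfies our two conditions with $\Psi$ unchanged.

Now require $u$ to be rigid also on a ball of radius $r$ around each nonterminal node, and use the form
\begin{equation}\label{net}
2\kappa\|Du\|_{L^2}^2+\sum_ek_ee(u)^2.
\end{equation}
As $r\to0$, the first condition holds because the network energy dominates the response. For the second, modify $v$ by a curl as in Step 2, making it equal to the minimizing vector $U_p$ near each new ball. The squared $H^1$ cost is $O(r)$. We fix $r$ so small that, in addition, each bar meets only the two balls at its ends.

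\medskip
{\em Step 4: thin fibers.} Let $I_e$ be the part of the bar $e$ between its end balls, and let $Z_e$ be the cylinder of radius $\varrho$ around the whole bar. We claim that the forms $\int_\cO2\nu_\varrho|Du|^2$, with
\[
\nu_\varrho=\kappa+\varrho^{-4}1_{\rm balls}+\sum_e\frac{k_e|I_e|}{3\pi\varrho^2}\,1_{Z_e},
\]
approximate (\ref{net}) as $\varrho\to0$.

A field of bounded energy is within $O(\varrho^2)$ of a rigid motion in $H^1$ on each ball. By the trace theorem, its average over a cross-section of $Z_e$ inside that ball differs from the corresponding rigid value by $O(\varrho)$. Take the third coordinate along $e$. Since $Du$ is traceless, $2|Du|^2\ge3(\partial_3u_3)^2$. Apply the Cauchy--Schwarz inequality between two cross-sections just inside the end balls, let $\varrho\to0$, and then move the sections to the ends of $I_e$. The lower limit of the fiber energy is at least $k_ee(u)^2$. This proves the first condition.

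For the second, take smooth functions $w_1,w_2,w_3,\vartheta$ of $x_3$ and set
\[
W=\begin{pmatrix}w_1-\frac12w_3'x_1+\frac12w_1''x_1^2-\vartheta x_2\\[1mm] w_2-\frac12w_3'x_2+\frac12w_2''x_2^2+\vartheta x_1\\[1mm] w_3-w_1'x_1-w_2'x_2\end{pmatrix}.
\]
Then $\dv W=0$ and $2|DW|^2=3(w_3')^2$ on the axis. Every rigid motion has this form, and $v$ is rigid near both ends of $I_e$. We can therefore arrange that $W=v$ near both ends, with $|I_e|\int_{I_e}(w_3')^2$ arbitrarily close to $e(v)^2$.

The Poincar\'e lemma for the retraction onto the axis gives $W-v=\curl\psi$ in a thin cylinder around $I_e$, where $\psi$ is smooth and vanishes on the axis and near the ends. Let $\chi_\varrho$ be a smooth cutoff in the logarithm of the distance to the axis, equal to $1$ up to distance $\varrho$ and to $0$ beyond $\varrho^{1/2}$. Since $|\psi|$ is bounded by a multiple of that distance,
\[
\|\curl(\chi_\varrho\psi)\|^2_{H^1}=O(1/|\log\varrho|).
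\]
For small $\varrho$, these corrections have disjoint supports, which avoid the balls and the other fibers. Adding them to $v$ gives fields that converge to $v$ in $H^1$, with limiting energy arbitrarily close to (\ref{net}). A diagonal choice gives the second condition. Taking $\nu_0=\nu_\varrho$ with $\varrho$ small completes the proof.\qed

\end{document}
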